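\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques1}{Question 1}
\newtheorem*{ques2}{Question 2}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Res}{\mathrm{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
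\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[]{Every Brauer--Manin obstruction is induced by a geometrically unirational variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brauer--Manin obstruction, Severi--Brauer variety, Weil restriction}
\thanks{\textit{MSC 2020}: 14G12, 14G05, 14F22}

\begin{abstract}
Let $X$ be a smooth projective geometrically integral variety over a number field $k$, and let $B$ be a finite subgroup of its Brauer group.

We embed a blow-up of $X$ in a smooth projective geometrically unirational variety $Y$ whose Brauer group modulo constants is $B$, and on which $B$ takes the same local values as on $X$. The rational points of $Y$ are dense in its Brauer--Manin set, unconditionally. Hence an ad\'elic point of the blow-up is orthogonal to $B$ exactly when it is a limit of rational points of $Y$, and $Y$ has a rational point exactly when $B$ does not obstruct the Hasse principle on $X$.
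\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically integral variety over a number field $k$. Following Manin \cite{Manin}, each subgroup $B\subset\Br(X)$ defines a closed set $X(\A_k)^B$ of ad\'elic points, which contains the closure $\overline{X(k)}$ of the rational points.

For a curve embedded in its Jacobian $J$, this construction has a description in which no Brauer class appears. If the Tate--Shafarevich group of $J$ is finite, then
\[
X(\A_k)^{\Br}=X(\A_k)\cap\overline{J(k)},
\]
up to connected components at the infinite places. This is a theorem of V.~Scharaschkin \cite{Sch}, and it underlies the Mordell--Weil sieve. It has had no counterpart for a simply connected variety, whose maps to abelian varieties are all constant, or for transcendental Brauer classes.

\begin{ques1}
For arbitrary $X$ and finite $B$, is $X(\A_k)^B$ cut out by the closure of the rational points of an ambient variety whose arithmetic is completely known?
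\end{ques1}

Rationally connected varieties are natural candidates, since J.-L.~Colliot-Th\'el\`ene conjectures that their rational points are dense in the Brauer--Manin set \cite[Conjecture 14.1.2]{CTS}. Their Brauer groups are also known to be varied. J.~Berg et al.\ \cite{Berg} found conic bundles on which arbitrarily many classes are needed for an obstruction. Y.~Liang and Y.~Liu \cite{LL} showed that, when $k$ contains enough roots of unity, any pair $0\ne B_0\subset B$ of finite abelian groups occurs as the smallest obstructing subgroup and the Brauer group of a normic bundle. These results realise abstract groups. One can ask for more, namely that an obstruction on a given variety be pulled back from a rationally connected one.

\begin{ques2}
If $X(\A_k)^{\Br}=\varnothing$, does $X$ admit a rational map to a smooth projective rationally connected variety without rational points?
\end{ques2}

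We answer Question 2, and Question 1 up to a blow-up of $X$, with no assumption on $X$, $B$ or $k$. Below, $\ind(Y)$ is the least positive degree of a zero-cycle on $Y$, and $\ind_B(X)$ is the least $d>0$ such that some family of local zero-cycles of degree $d$ on $X$ is orthogonal to $B$.

\begin{thm}[Theorem \ref{main}]
Let $B\subset\Br(X)$ be a finite subgroup. There exist a birational morphism $X'\to X$ of smooth projective varieties and a closed embedding of $X'$ in a smooth projective geometrically unirational variety $Y$ with the following properties.
\begin{enumerate}
\item The group $B$ lifts to a subgroup of $\Br(Y)$ which maps isomorphically onto the cokernel of $\Br(k)\to\Br(Y)$.
\item At every place, the local points of $X$ and of $Y$ define the same characters of $B$. So do their local zero-cycles of each degree.
\item For every finite extension $l/k$, the set $Y(l)$ is dense in $Y(\A_l)^B$. Consequently
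\[
X'(\A_l)^B=X'(\A_l)\cap\overline{Y(l)}.
\]
\item We have $Y(k)\ne\varnothing$ if and only if $X(\A_k)^B\neq\varnothing$, and $\ind(Y)=\ind_B(X)$.
\end{enumerate}
If $B$ consists of algebraic classes, then $Y$ can be chosen geometrically rational.
\end{thm}

Under Colliot-Th\'el\`ene's conjecture, maps to rationally connected varieties can give no obstruction finer than the Brauer--Manin obstruction. The theorem shows, unconditionally, that they give all of it (Corollary \ref{corHP}). Applied to a scheme of dimension $0$, the construction also yields the main theorem of \cite{LL} over every number field, with varieties that satisfy the conjecture (Corollary \ref{corLL}). We do not prove the conjecture for any variety given in advance. The density in (3) is a property of the $Y$ that we build.

The variety $Y$ is fibred over an approximation $Z$ to the classifying space of a product of groups $\PGL_n$, in the sense of B.~Totaro \cite{Totaro}. The space $Z$ contains $X$ and carries Azumaya algebras extending generators of $B$. Each factor of the fibre expresses a condition
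\begin{equation}\tag{$\star$}\label{star}
\text{the algebra $\cC$ is split by adjoining a root of the polynomial $P$.}
\end{equation}
We choose $P$ so that \eqref{star} holds along $X$, while $P$ splits into linear factors far from $X$. There \eqref{star} forces $\cC$ itself to split. This is done once near the boundary of $Z$, to remove ramification, and once in the $v$-adic topology, to remove unwanted local values. Section \ref{sec3} computes the Brauer group and the closure of the rational points for such fibrations, and Section \ref{sec4} chooses the polynomials.

Removing ramification by a generic splitting variety goes back to M.~Artin and D.~Mumford \cite{AM} and to Colliot-Th\'el\`ene and M.~Ojanguren \cite{CTO}. Our density argument is a descent under $\PGL_n$, whose link with the Brauer--Manin obstruction is classical \cite[\S5.3]{Sk}. The plan of first producing the classes and then cutting down their local values is that of \cite{Berg,LL}. For locally constant classes, the Brauer--Manin obstruction is related to the elementary obstruction, and so to maps to torsors under tori; see \cite{BCS,Wit}. J.~Demeio \cite{Demeio} relates Brauer classes to descent along ramified covers.

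The closest geometric statement is due to F.~Bogomolov and Y.~Tschinkel \cite{BT}: over $\overline{\mathbb F}_p$, unramified classes are induced from unramified classes on finite quotients of products of projective spaces. In Section \ref{sec5} we show that, over number fields, homogeneous spaces with finite stabilisers cannot play the role of $Y$.

\section{Notation and preliminaries}

\subsection{Notation and conventions}

Throughout, $k$ is a number field. For a place $v$, the absolute value $|\cdot|_v$ is extended to all finite extensions of $k_v$. For a $k$-variety $X$, we write $\overline{\Br}(X)$ for the cokernel of $\Br(k)\to\Br(X)$, and $\Br_1(X)$ for the kernel of $\Br(X)\to\Br(X_{\overline k})$. The Severi--Brauer scheme of an Azumaya algebra $\cC$ is $\SB(\cC)$, and $\Res$ denotes Weil restriction.

Let $X$ be smooth and projective, let $B$ be a finite abelian group with dual $\widehat B$, and let $b:B\to\Br(X)$ be a homomorphism. For a finite extension $L/k_v$ and $x\in X(L)$, define $\lambda(x)\in\widehat B$ by $\lambda(x)(e)=\inv_L\,b(e)(x)$. Put
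\[
\Lambda_v(X)=\lambda(X(k_v))\subset\widehat B .
\]
Let $\Sigma_v(X)\subset\Z\oplus\widehat B$ be the subgroup generated by all the pairs $([L:k_v],\lambda(x))$. Corestriction preserves local invariants, so $\Sigma_v(X)$ records the degrees and the Brauer--Manin pairings of the zero-cycles on $X_{k_v}$. In particular, the groups $\Sigma_v(X)$ determine $\ind_B(X)$.

We use the following standard facts freely; see \cite{CTS}.
\begin{itemize}
\item The map $\lambda$ is locally constant on $X(L)$, and the $L$-points of a dense open subset of $X$ are dense in $X(L)$.
\item For almost all $v$, the map $\lambda$ vanishes on $X(L)$ for every finite $L/k_v$.
\item On a smooth quasi-projective variety, every Brauer class is represented by an Azumaya algebra, and purity holds for the Brauer group.
\end{itemize}

\subsection{Preliminaries}

\subsubsection{Weil restrictions of Severi--Brauer varieties}

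\begin{lem}\label{weil}
Let $F$ be a field of characteristic $0$. Let $E_j$ be finitely many \'etale $F$-algebras, let $C_j$ be central simple $F$-algebras, and put
\[
V=\prod_j\Res_{E_j/F}\,\SB(C_j\otimes_FE_j).
\]
\begin{enumerate}
\item The variety $V$ has an $F$-point if and only if $E_j$ splits $C_j$ for every $j$. In this case $V$ is $F$-rational.
\item If the $E_j$ are fields, then $\Br(F)\to\Br(V)$ is surjective, and its kernel is generated by the classes $[E_j:F]\,[C_j]$.
\item Let $A\supset\Q$ be a discrete valuation ring with fraction field $F$ and residue field $\kappa$, over which the $C_j$ extend to Azumaya algebras. Then $A$ is dominated by a discrete valuation ring of $F(V)$ of ramification index $1$, in whose residue field $\kappa$ is algebraically closed.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from the definition of Weil restriction, since a Weil restriction of a projective space is rational.

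(2). Over $\overline F$, the variety $V$ is a product of projective spaces indexed by the embeddings of the $E_j$. Thus $\Br(V_{\overline F})=0$ and $\Pic(V_{\overline F})$ is a permutation module. The Hochschild--Serre spectral sequence gives an exact sequence
\[
\HH^0(F,\Pic(V_{\overline F}))\longrightarrow\Br(F)\longrightarrow\Br(V)\longrightarrow0 .
\]
The first group is generated by the orbit sums. The $j$-th orbit sum is the corestriction of the hyperplane class of the factor $\SB(C_j\otimes E_j)$ of $V_{E_j}$. That class maps to $\pm[C_j\otimes E_j]$ in $\Br(E_j)$, whose corestriction is $\pm[E_j:F][C_j]$.

(3). Let $\cC_j$ be an Azumaya algebra extending $C_j$, and let $A_j$ be the integral closure of $A$ in $E_j$. It is finite and free over $A$. The scheme
\[
\mathcal V=\prod_j\Res_{A_j/A}\,\SB(\cC_j\otimes_AA_j)
\]
is smooth over $A$ with generic fibre $V$, by \cite[\S7.6]{BLR}. The algebra $A_j\otimes_A\overline\kappa$ is a product of local Artin algebras, over each of which the Severi--Brauer scheme is a projective space. So $\mathcal V_{\overline\kappa}$ is a product of iterated affine bundles over projective spaces, and is integral. Take the local ring of $\mathcal V$ at the generic point of its special fibre.
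\end{proof}

\subsubsection{Splitting polynomials}

\begin{lem}\label{poly}
Let $R\neq0$ be a reduced finitely generated $k$-algebra, with total ring of fractions $K=\prod_\nu K_\nu$. Fix an integer $n\geq1$ and finitely many classes in $\Br(K)$. Then there is a monic $Q\in R[T]$, of degree divisible by $n$ and irreducible over each $K_\nu$, such that $K[T]/(Q)$ splits all these classes.
\end{lem}

\begin{proof}
For each $\nu$ choose a finite extension $K'_\nu/K_\nu$ splitting the classes. A finitely generated field of characteristic $0$ has extensions of every degree, so we may enlarge the $K'_\nu$ until their degrees are equal and divisible by $n$. Choose $\theta\in\prod K'_\nu$ whose components are primitive elements. After multiplying $\theta$ by a suitable non-zero-divisor of $R$, its characteristic polynomial has coefficients in $R$.
\end{proof}

For a monic polynomial $Q$ of degree $d$, we put
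\[
Q^\circ=(T-1)(T-2)\cdots(T-d).
\]

\subsubsection{A uniform implicit function theorem}

Let $Z\subset\PP^N_k$ be a locally closed subvariety. Let $X\subset Z$ be a reduced subvariety which is closed in $\PP^N$. Write $X$ as the common zero set of forms $h_1,\dots,h_u$ of the same degree $e$ in the coordinates $t_0,\dots,t_N$. For a point $z$ over a finite extension of $k_v$, put
\begin{equation}\label{rho}
\rho_v(z)=\frac{\max_j|h_j(z)|_v}{\max_a|t_a(z)|_v^{\,e}}.
\end{equation}

\begin{lem}\label{tube}
Let $I\to Z$ be a smooth morphism of varieties with a section over $X$, and let $v$ be a place. There is an $\varepsilon>0$ such that, for every finite extension $L/k_v$, every $z\in Z(L)$ with $\rho_v(z)<\varepsilon$ lifts to $I(L)$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of points $z_j\in Z(L_j)$ that do not lift, with $\rho_v(z_j)\to0$. Let $L^*$ be a non-principal ultraproduct of the fields $L_j$. Let $R\subset L^*$ be the ring of elements represented by bounded sequences. It is a valuation ring containing $k$, and its maximal ideal consists of the sequences that tend to $0$ along the ultrafilter. Newton's method in the complete fields $L_j$ shows that $R$ is henselian.

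Scale the coordinates of each $z_j$ so that the largest has absolute value $1$. We get an $R$-point $z^*$ of the closure of $Z$. Its reduction lies on $X$, so $z^*\in Z(R)$. The reduction lifts to $I$ through the section. As $I\to Z$ is smooth and $R$ is henselian, $z^*$ lifts to $I(R)$, hence to $I(L^*)$. By \L o\'s's theorem, infinitely many of the $z_j$ lift, a contradiction.
\end{proof}

\section{Unramified Brauer groups and rational points of splitting bundles}\label{sec3}

In this section we define the fibrations given by conditions of the form \eqref{star}. We study them under the assumption that certain classes are unramified. That assumption will be met in Section \ref{sec4}.

\subsection{Classifying varieties}\label{classifying}

Let $G_0$ be either $\PGL_n$ or its maximal torus $\Res_{E/k}\G_m/\G_m$, where $E/k$ is a field extension of degree $n$. For every field $L\supset k$, the map $\HH^1(L,G_0)\to\Br(L)$ is injective. Denote its image by $H(L)$. It consists of the classes of index dividing $n$ in the first case, and of the classes split by $E\otimes_kL$ in the second. By class field theory, for every finite extension $l/k$ and every $D\in\Br(l)$,
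\begin{equation}\label{Hlocal}
D\in H(l)\iff D_w\in H(l_w)\ \text{ for all places $w$ of $l$}.
\end{equation}

Let $G_0$ act on the matrix algebra $M_n$ by conjugation. For $r>n^2$, let $W_0\subset\PP(M_n^r)$ be the open set of $r$-tuples of matrices that span $M_n$. Its complement has codimension $r-n^2+1\geq2$. Sending a tuple to its space of linear relations makes $W_0$ a Zariski locally trivial $\PGL(M_n)$-torsor over a Grassmannian, and $G_0$ is a reductive subgroup of $\PGL(M_n)$. Hence $Z_0=W_0/G_0$ is a smooth quasi-projective variety, and $W_0\to Z_0$ is a $G_0$-torsor.

For $m,s\geq0$ put
\[
W=W_0^m\times\PP^s,\qquad Z=Z_0^m\times\PP^s,\qquad F=k(Z).
\]
Twisting $M_n$ by the $i$-th torsor gives an Azumaya algebra $\cB_i$ of degree $n$ on $Z$. Let $\beta_i$ be its class.

\begin{lem}\label{Z}\leavevmode
\begin{enumerate}
\item Let $l/k$ be finite and let $D=(D_i)\in H(l)^m$. There are a dense open subset $W^D$ of a product of projective spaces over $l$ and a morphism $W^D\to Z_l$ such that, for every field $L\supset l$, the image of $W^D(L)$ is
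\[
\{z\in Z(L)\mid \beta_i(z)=D_i\text{ in }\Br(L)\text{ for all }i\}.
\]
\item We have $\Br(Z)=\Br(k)\oplus\bigoplus_{i=1}^m\langle\beta_i\rangle$. The order of $\beta_i$ divides $n$ and is divisible by the order of each element of $H(k)$.
\item Let $X$ be a projective $k$-variety, and let $\alpha_1,\dots,\alpha_m\in\Br(X)$ come from $\HH^1(X,G_0)$. For suitable $r$ and $s$, there is a closed embedding $X\subset Z$ with $\beta_i|_X=\alpha_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Let $W^D$ be the twist of the $G_0^m$-torsor $W_l\to Z_l$ by the class corresponding to $D$. A point lifts to the twist exactly when the fibre of $W$ over it has this class. The action on $M_n^r$ is linear, so by Hilbert's Theorem 90 the twist of $\PP(M_n^r)$ is again a projective space.

(2). By purity $\Br(W)=\Br(k)$. So after subtracting a constant, a class $\gamma\in\Br(Z)$ vanishes on $W$. The generic fibre of $W\to Z$ has a point over the function field of $\prod_i\SB(\cB_i)_F$, so $\gamma$ vanishes over that field. By Lemma \ref{weil}(2), $\gamma$ is a combination of the $\beta_i$. The variety $Z_0$ has a $k$-point at which its Azumaya algebra splits. Restricting to the factors through this point shows that the sum is direct. Finally, $\cB_i$ has degree $n$, and by (1) its class specialises to every element of $H(k)$.

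(3). Choose a $G_0$-torsor over $X$ giving $\alpha_i$, and let $\mathcal A_i$ be the associated Azumaya algebra. For a sufficiently ample line bundle $\mathcal L$ and large $r$, each $\mathcal A_i\otimes\mathcal L$ is generated by $r$ sections. These define an equivariant map from the torsor to $W_0$. We get a morphism $X\to Z_0$ along which $W_0$ pulls back to the given torsor. Combine these $m$ morphisms with a closed embedding $X\subset\PP^s$.
\end{proof}

\subsection{Splitting bundles}

Fix a projective closure $Z\subset\overline Z\subset\PP^N$.

\begin{defn}
A \emph{splitting datum} is a finite family $\Phi=(P_j,\cC_j)_j$, where $P_j\in F[T]$ is monic and irreducible and $\cC_j$ is an Azumaya algebra on $Z$.

Let $U\subset Z$ be a dense open set on which the $P_j$ have regular coefficients and invertible discriminants. Let $U_j\to U$ be the finite \'etale cover defined by $P_j$. The \emph{splitting bundle} of $\Phi$ is the fibre product over $U$
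\[
V_\Phi=\prod_j\Res_{U_j/U}\bigl(\SB(\cC_j)\times_ZU_j\bigr).
\]
A \emph{model} of $\Phi$ is a smooth projective compactification $Y$ of $V_\Phi$ on which the projection extends to a morphism $p:Y\to\overline Z$.
\end{defn}

The morphism $V_\Phi\to U$ is smooth and projective with geometrically integral fibres. Models exist by resolution of singularities. For a field $L\supset k$ and a point $y\in V_\Phi(L)$ with image $z\in U(L)$, Lemma \ref{weil}(1) gives:
\begin{equation}\label{root}
\text{if $P_j(z)\in L[T]$ has a root in $L$, then $\cC_j(z)$ is split.}
\end{equation}

\subsection{Brauer groups and rational points}

\begin{thm}\label{bundle}
Let $Y$ be a model of a splitting datum $\Phi$. Assume that $p^*\beta_1,\dots,p^*\beta_m\in\Br(k(Y))$ belong to $\Br(Y)$.
\begin{enumerate}
\item The map $p^*:\Br(Z)\to\Br(Y)$ is surjective, and its kernel is generated by the classes $\deg(P_j)\,[\cC_j]$.
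\item For every finite extension $l/k$, the closure of $Y(l)$ in $Y(\A_l)$ is the set of ad\'elic points orthogonal to $p^*\beta_1,\dots,p^*\beta_m$.
\item The variety $Y$ is geometrically unirational. If $G_0$ is a torus, it is geometrically rational.
\end{enumerate}
\end{thm}

\begin{proof}
(1). The map is well defined by the assumption and Lemma \ref{Z}(2). Its kernel is given by Lemma \ref{weil}(2). By the same lemma, every $\omega\in\Br(Y)$ equals $p^*\gamma$ for some $\gamma\in\Br(F)$.

Let $A$ be the local ring of a prime divisor of $Z$, and let $A'$ be the valuation ring of $k(Y)$ given by Lemma \ref{weil}(3). Write $\kappa\subset\kappa'$ for their residue fields. Since $Y$ is proper, $\omega$ has no residue at $A'$. That residue is the image of the residue of $\gamma$ at $A$ under $\HH^1(\kappa,\Q/\Z)\to\HH^1(\kappa',\Q/\Z)$. This map is injective because $\kappa$ is algebraically closed in $\kappa'$. Hence $\gamma\in\Br(Z)$ by purity.

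(2). The set of orthogonal points is closed and contains $Y(l)$. Conversely, let $(y_w)$ belong to it, and let $S$ be a non-empty finite set of places of $l$ at which we wish to approximate. Write
\[
[\cC_j]=c_j+\sum_ia_{ij}\beta_i,\qquad c_j\in\Br(k),\quad a_{ij}\in\Z .
\]
Enlarge $S$ so that, for $w\notin S$, the classes $c_j$ and $(p^*\beta_i)(y_w)$ vanish in $\Br(l_w)$. After a small change we may assume that $y_w\in V_\Phi(l_w)$ for $w\in S$.

By orthogonality and the Albert--Brauer--Hasse--Noether theorem, there are classes $D_i\in\Br(l)$ with localisations $(p^*\beta_i)(y_w)$ at all $w$. By \eqref{Hlocal} they lie in $H(l)$. For $w\in S$, the point $p(y_w)$ lifts to $W^D(l_w)$ by Lemma \ref{Z}(1). Weak approximation on $W^D$ gives a point $z\in U(l)$, close to $p(y_w)$ for $w\in S$, with $\beta_i(z)=D_i$ for all $i$.

Let $V_z$ be the fibre of $V_\Phi$ over $z$. For $w\in S$ it has an $l_w$-point close to $y_w$, because $V_\Phi\to U$ is smooth. For $w\notin S$, all the algebras $\cC_j(z)$ split over $l_w$. So the \'etale algebra $l[T]/(P_j(z))$ splits $\cC_j(z)$ everywhere locally, and therefore globally. By Lemma \ref{weil}(1), the smooth variety $V_z$ is $l$-rational. Weak approximation on $V_z$ gives the required rational point.

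(3). By Lemma \ref{Z}(2), all the $\cC_j$ split over the purely transcendental extension $\overline k(W)$ of $\overline k$. By Lemma \ref{weil}(1), the variety $V_\Phi\times_ZW$ is then geometrically rational, and it dominates $Y$. If $G_0$ is a torus, $Z_{\overline k}$ is birational to a toric variety and the $\cC_j$ already split over $\overline k(Z)$. So $Y_{\overline k}$ is rational.
\end{proof}

\section{Varieties inducing a given Brauer--Manin obstruction}\label{sec4}

We now choose the splitting datum in terms of a given variety. Our aim is the following theorem.

\begin{thm}\label{main}
Let $X$ be a smooth projective geometrically integral $k$-variety, and let $B\subset\Br(X)$ be a finite subgroup. There exist a birational morphism $X'\to X$ with $X'$ smooth and projective, a smooth projective geometrically unirational variety $Y$ containing $X'$ as a closed subvariety, and a homomorphism $B\to\Br(Y)$ lifting the inclusion $B\subset\Br(X)=\Br(X')$, such that:
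\begin{enumerate}
\item the induced map $B\to\overline{\Br}(Y)$ is an isomorphism;
\item $\Lambda_v(Y)=\Lambda_v(X)$ and $\Sigma_v(Y)=\Sigma_v(X)$ for every place $v$;
\item for every finite extension $l/k$, we have $\overline{Y(l)}=Y(\A_l)^B$, and therefore $X'(\A_l)^B=X'(\A_l)\cap\overline{Y(l)}$;
\item $Y(k)\neq\varnothing$ if and only if $X(\A_k)^B\ne\varnothing$, and $\ind(Y)=\ind_B(X)$.
\end{enumerate}
If $B\subset\Br_1(X)$, then $Y$ can be chosen geometrically rational.
\end{thm}

\subsection{The obstruction without Brauer classes}

In the next two corollaries, $X$ is as in Theorem \ref{main}.

\begin{cor}\label{corHP}
The following are equivalent.
\begin{enumerate}
\item The set $X(\A_k)^{\Br}$ is empty.
\item There is a rational map from $X$ to a smooth projective rationally connected variety which has no rational point, and for which the Brauer--Manin obstruction is the only obstruction to the Hasse principle.
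\end{enumerate}
The same holds with $\Br_1$ in (1) and ``geometrically rational'' in place of ``rationally connected'' in (2).
\end{cor}

\begin{proof}
If (1) holds, then by compactness a finite subgroup $B$ obstructs, and Theorem \ref{main} gives (2). Conversely, the target $Y$ in (2) has $Y(\A_k)^{\Br}=\varnothing$. Resolve the map to a morphism $X'\to Y$. Then $X'(\A_k)^{\Br}=\varnothing$ by functoriality. Since $\Br(X')=\Br(X)$ and the maps $X'(k_v)\to X(k_v)$ are surjective, (1) follows. For the last assertion, note that $\Br(Y)=\Br_1(Y)$ when $Y$ is geometrically rational.
\end{proof}

\begin{cor}\label{corfinite}
Suppose that $\overline{\Br}(X)$ is finite. Then one can choose $X'\subset Y$ in Theorem \ref{main} so that
\[
X'(\A_k)^{\Br}=X'(\A_k)\cap\overline{Y(k)},
\]
and so that $Y$ has a zero-cycle of degree $1$ if and only if there is no Brauer--Manin obstruction to a zero-cycle of degree $1$ on $X$.
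\end{cor}

\begin{proof}
The group $\Br(X)$ is torsion, so a finite subgroup $B$ surjects onto $\overline{\Br}(X)$.
\end{proof}

The hypothesis holds for rationally connected varieties and, by \cite{SZ}, for K3 surfaces. For these, density of rational points in the Brauer--Manin set is thus equivalent to the equality $\overline{X'(k)}=X'(\A_k)\cap\overline{Y(k)}$. This has the same form as the conjecture for a curve in its Jacobian.

\subsection{A refinement}

The construction needs neither the connectedness of $X$ nor the injectivity of $B\to\Br(X)$.

\begin{thm}\label{refined}
Let $X$ be a smooth projective $k$-variety, not necessarily connected, with $X(k_v)\ne\varnothing$ for almost all $v$. Let $B$ be a finite abelian group and let $b:B\to\Br(X)$ be a homomorphism. There exist a smooth projective geometrically unirational variety $Y$, a morphism $f$ from a dense open subset of $X$ to $Y$, and a homomorphism $\iota:B\to\Br(Y)$ with $f^*\iota=b$ on that subset, such that:
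\begin{enumerate}
\item $\iota$ induces an isomorphism $B\simeq\overline{\Br}(Y)$;
\item $\Lambda_v(Y)=\Lambda_v(X)$ and $\Sigma_v(Y)=\Sigma_v(X)$ for every place $v$;
\item $\overline{Y(l)}=Y(\A_l)^B$ for every finite extension $l/k$.
\end{enumerate}
If $b(B)\subset\Br_1(X)$, then $Y$ can be chosen geometrically rational.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{refined}]
A geometrically integral variety has points in almost all completions, so Theorem \ref{refined} applies. Resolve $f$ to a morphism $X'\to Y$, choose an embedding $X'\subset\PP^M$, and replace $Y$ by $Y\times\PP^M$. This preserves all the properties of $Y$ and gives (1)--(3).

The sets $\Lambda_v$ determine whether some ad\'elic point is orthogonal to $B$. So (2) and (3) give the first assertion of (4), and (2) gives $\ind_B(X)=\ind_B(Y)$. By reciprocity $\ind_B(Y)$ divides $\ind(Y)$.

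For the reverse divisibility we use a theorem of Y.~Liang \cite{Liang}. Suppose that a smooth projective rationally connected variety $Y$ has its rational points dense in the Brauer--Manin set over every finite extension of $k$. Then the local-global sequence for zero-cycles on $Y$ is exact. In particular, for every family $(z_v)$ of local zero-cycles orthogonal to $\Br(Y)$ and every $d\geq1$, some global zero-cycle agrees with $z_v$ in $\mathrm{CH}_0(Y_{k_v})/d$ at every finite place $v$.

The hypothesis holds by (3). By (1), a family of constant degree that is orthogonal to $B$ is orthogonal to $\Br(Y)$. Taking $d=\ind(Y)$ shows that $\ind(Y)$ divides $\ind_B(Y)$.
\end{proof}

The case $\dim X=0$ strengthens the main theorem of \cite{LL}.

\begin{cor}\label{corLL}
Let $0\neq B_0\subset B$ be finite abelian groups. Over any number field $k$, there is a smooth projective geometrically rational variety $Y$ with a homomorphism $B\to\Br(Y)$ satisfying (1) and (3) of Theorem \ref{refined}, such that for every subgroup $B'\subset B$,
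\[
Y(\A_k)^{B'}=\varnothing\iff B_0\subset B'.
\]
\end{cor}

\begin{proof}
Let $\Lambda\subset\widehat B$ be the set of characters that are non-trivial on $B_0$, and fix a finite place $w$.

Choose $a_1,a_2\in k^*$ independent in $k_w^*/k_w^{*2}$. At almost all places one of $a_1,a_2,a_1a_2$ is a square. Choose $a_3\in k^*$ which is a non-square at $w$ and a square at the other exceptional places. Let $X_0$ be the disjoint union of the spectra of the quadratic fields defined by $a_1,a_2,a_1a_2,a_3$. It has a $k_v$-point exactly when $v\ne w$.

Choose a number field $l/k$ with $l\otimes_kk_w\simeq k_w^{\Lambda}\times L_0$, where $L_0/k_w$ is a quadratic field extension. For $e\in B$, define $b(e)\in\Br(l)$ by its invariants: $\chi(e)$ at the place indexed by $\chi\in\Lambda$, $-\sum_\chi\chi(e)$ at the place given by $L_0$, and $0$ elsewhere. Extend $b$ by zero to $X=X_0\sqcup\Spec(l)$.

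Then $\Lambda_w(X)=\Lambda$, and $\Lambda_v(X)=\{0\}$ for $v\ne w$. Let $Y$ be given by Theorem \ref{refined}. The set $Y(\A_k)^{B'}$ is empty exactly when every character trivial on $B'$ is trivial on $B_0$, that is, when $B_0\subset B'$.
\end{proof}

It remains to prove Theorem \ref{refined}.

\subsection{Preparation for the proof}

Write $B=\bigoplus_{i=1}^m\Z/n_i\Z$ with generators $e_i$, and put $\alpha_i=b(e_i)$. We choose $G_0$ so that each $\alpha_i$ comes from $\HH^1(X,G_0)$, and so that $H(k)$ contains an element of order $n_i$ for each $i$.

In general, represent the $\alpha_i$ by Azumaya algebras. After tensoring with matrix algebras on each component of $X$, they have a common degree $n$ divisible by all the $n_i$. Take $G_0=\PGL_n$.

If the $\alpha_i$ are algebraic, choose instead a finite extension $E/k$ such that they vanish on $X_E$, and such that $E$ contains a cyclic extension of $k$ whose degree is the exponent of $B$. Take $G_0=\Res_{E/k}\G_m/\G_m$. The exact sequence $\HH^1(X,G_0)\to\Br(X)\to\Br(X_E)$ gives the first requirement. A class ramified at two primes inert in the cyclic extension gives the second.

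By Lemma \ref{Z}(3) we may assume that $X\subset Z\subset\overline Z\subset\PP^N$ with $\beta_i|_X=\alpha_i$. Since $X$ is projective, it is closed in $\overline Z$. It is disjoint from the boundary $\Delta=\overline Z\setminus Z$.

Choose the coordinates $t_0,\dots,t_N$ so that none of them vanishes on a component of $X$. Let $R_a$ be the coordinate ring of $\overline Z_a=\overline Z\cap\{t_a\neq0\}$. Let $\cO\subset F$ be the semilocal ring of $Z$ at the generic points of $X$, and let $K=\prod K_\nu$ be the product of its residue fields. Then $R_a\subset\cO$, and $K$ is the total ring of fractions of the image of $R_a$ in $K$.

\begin{defn}
Let $P\in\cO[T]$ be monic and let $\cC$ be an Azumaya algebra on $Z$. The pair $(P,\cC)$ is \emph{adapted} to $X$ if $P$ is irreducible over each $K_\nu$ and $K[T]/(P)$ splits $\cC$.
\end{defn}

This condition depends only on the image of $P$ in $K[T]$.

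\begin{lem}\label{adapted}
A finite family $\Phi$ of adapted pairs is a splitting datum. We can choose $U$ to contain the generic points of $X$, and $V_\Phi\to U$ then has a section $f$ over a dense open subset of $X$.
\end{lem}

\begin{proof}
The ring $\cO$ is normal, so the monic factors of $P$ in $F[T]$ lie in $\cO[T]$. Hence $P$ is irreducible over $F$. It is separable over each $K_\nu$, so its discriminant is a unit of $\cO$. The section exists by Lemma \ref{weil}(1).
\end{proof}

\begin{prop}\label{unramified}
There is a finite family $\Phi_1$ of adapted pairs such that:
\begin{enumerate}
\item the classes $\deg(P)[\cC]$ for $(P,\cC)\in\Phi_1$ generate the subgroup $\bigoplus_i\langle n_i\beta_i\rangle$ of $\Br(Z)$;
\item if $Y$ is a model of any splitting datum containing $\Phi_1$, then $p^*\beta_i\in\Br(Y)$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $a$, Lemma \ref{poly} gives a monic $Q_a\in R_a[T]$ of degree divisible by $n$ such that all the pairs $(Q_a,\cB_i)$ are adapted. The closed subsets $X\cap\overline Z_a$ and $\Delta\cap\overline Z_a$ of the affine variety $\overline Z_a$ are disjoint. So there is a $g_a\in R_a$ equal to $0$ on the first and to $1$ on the second. Put
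\[
P_a=(1-g_a)\,Q_a+g_a\,Q_a^\circ\in R_a[T].
\]
This polynomial is monic and has the same image in $K[T]$ as $Q_a$. Let $\Phi_1$ consist of the pairs $(P_a,\cB_i)$ and $(T,\cB_i^{\otimes n_i})$. The latter are adapted because $n_i\alpha_i=0$. Assertion (1) holds because $n\beta_i=0$.

For (2), let $A$ be the local ring of a prime divisor of $Y$, and let $z\in\overline Z$ be the image of its closed point. If $z\in Z$, then $p^*\beta_i\in\Br(A)$. Otherwise $z\in\Delta\cap\overline Z_a$ for some $a$. Then $R_a\subset A$, and $P_a$ reduces to $Q_a^\circ$ over the residue field of $A$. By Hensel's lemma, $P_a$ has a root in the fraction field $L$ of the completion of $A$. Apply \eqref{root} to the $L$-point given by the generic point of $Y$. It shows that $p^*\beta_i$ vanishes in $\Br(L)$, so its residue at $A$ is zero. We conclude by purity.
\end{proof}

\subsection{Proof of the refinement}

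\begin{proof}[Proof of Theorem \ref{refined}]
We enlarge $\Phi_1$ so as to remove the local values that do not occur on $X$.

\medskip
\textbf{The bad places.}
By Proposition \ref{unramified}, the $\beta_i$ extend to a projective model of $\Phi_1$. So there is a finite set $S$ of non-complex places such that, for $v\notin S$, we have $X(k_v)\ne\varnothing$ and the $\beta_i$ vanish on $V_{\Phi_1}(L)$ for every finite $L/k_v$.

For $v\in S$ choose an integer $\mu_v\geq2$ with
\begin{equation}\label{mu}
(\mu_v,0)\in\Sigma_v(X).
\end{equation}
For finite $v$, a suitable multiple of any closed point provides one. For real $v$, a complex point allows us to take $\mu_v=2$. Choose a central simple $k$-algebra $C$ with invariant $1/\mu_v$ at each $v\in S$; the sum of the invariants is corrected at a further finite place. A finite extension $L/k_v$ with $v\in S$ splits $C$ exactly when $\mu_v$ divides $[L:k_v]$. We regard $C$ as a constant Azumaya algebra on $Z$.

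\medskip
\textbf{A neighbourhood of $X$.}
Let $I$ be the variety of triples $(x,z,\varphi)$, where $x\in X$, $z\in Z$, and $\varphi$ is a family of isomorphisms $\cB_i(x)\simeq\cB_i(z)$. It is smooth over $X\times Z$, hence over $Z$. The identity isomorphisms give a section over $X$.

Choose equations $h_1,\dots,h_u$ of $X$ as in \eqref{rho}. By Lemma \ref{tube} there is an $\varepsilon>0$ such that, for $v\in S$, for $L/k_v$ finite and for $z\in Z(L)$,
\begin{equation}\label{near}
\rho_v(z)<\varepsilon\ \Longrightarrow\ \text{some $x\in X(L)$ has $\alpha_i(x)=\beta_i(z)$ for all $i$.}
\end{equation}

\medskip
\textbf{The splitting datum.}
By Lemma \ref{poly}, choose for each $a$ a monic $Q'_a\in R_a[T]$ of degree divisible by $n$ such that $(Q'_a,C)$ and all the $(Q'_a,\cB_i)$ are adapted. Put $h_{aj}=h_j/t_a^e\in R_a$. For $\tau\in k^*$, put
\[
P_{aj}=\frac{\tau\,Q'_a+h_{aj}\,(Q'_a)^\circ}{\tau+h_{aj}}.
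\]
Since $h_{aj}$ vanishes on $X$, this is a monic element of $\cO[T]$ with the same image in $K[T]$ as $Q'_a$. Moreover
\begin{equation}\label{difference}
P_{aj}-(Q'_a)^\circ=\frac{\tau}{\tau+h_{aj}}\,\bigl(Q'_a-(Q'_a)^\circ\bigr).
\end{equation}

Let $v\in S$, let $L/k_v$ be finite, and let $z\in Z(L)$ satisfy $\rho_v(z)\geq\varepsilon$. Choose $a$ with $|t_a(z)|_v$ maximal. Then $|h_{aj}(z)|_v\geq\varepsilon$ for some $j$. The coefficients of $Q'_a-(Q'_a)^\circ$ are polynomials in the ratios $t_{a'}/t_a$. Their absolute values at $z$ are therefore bounded by a constant $M$ independent of $L$ and $z$. If $|\tau|_v<\varepsilon$, the coefficients of \eqref{difference} at $z$ have absolute value at most
\[
\frac{M\,|\tau|_v}{\varepsilon-|\tau|_v}.
\]
The polynomial $(Q'_a)^\circ$ has the simple root $1$. By Newton's method, every monic polynomial over $L$ that is close enough to it has a root in $L$, and the closeness required does not depend on $L$. By weak approximation we can therefore fix $\tau\in k^*$, small at all $v\in S$, such that
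\begin{equation}\label{far}
\rho_v(z)\geq\varepsilon\ \Longrightarrow\ \text{some $P_{aj}$ is regular at $z$, and $P_{aj}(z)$ has a root in $L$.}
\end{equation}

Let $\Phi$ consist of $\Phi_1$ and all the pairs $(P_{aj},\cB_i)$ and $(P_{aj},C)$. These pairs are adapted. Choose $U$ as in Lemma \ref{adapted}, inside the open set used for $\Phi_1$. Let $Y$ be a model of $\Phi$, and let $f$ be the section given by that lemma.

\medskip
\textbf{The Brauer group and the rational points.}
By Proposition \ref{unramified}(2), Theorem \ref{bundle} applies to $Y$. It shows that $\Br(Y)$ is the quotient of
\[
\Br(Z)=\Br(k)\oplus\bigoplus_i\langle\beta_i\rangle
\]
by the classes $n_i\beta_i$ and by some multiples of the constant class $[C]$. The pairs $(P_{aj},\cB_i)$ add no relation, because $n$ divides $\deg P_{aj}$. The order of $\beta_i$ is divisible by $n_i$, by Lemma \ref{Z}(2) and the choice of $G_0$. So $\iota(e_i)=p^*\beta_i$ defines a homomorphism $\iota$ which satisfies (1). We have $f^*\iota=b$, since $p\circ f$ is the inclusion of a dense open subset of $X$ in $Z$. Assertion (3), and the assertions on unirationality and rationality, follow from Theorem \ref{bundle}(2) and (3).

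\medskip
\textbf{The local values.}
All the values of $\lambda$ are attained on any dense open subset. So the map $f$ gives $\Lambda_v(X)\subset\Lambda_v(Y)$ and $\Sigma_v(X)\subset\Sigma_v(Y)$. For the same reason, it is enough to check the reverse inclusions on points $y\in V_\Phi(L)$ with $L/k_v$ finite. Put $z=p(y)$. There are three cases.

If $v\notin S$, then $y$ projects to $V_{\Phi_1}(L)$, so $\lambda(y)=0$. Hence $\Lambda_v(Y)\subset\{0\}$ and $\Sigma_v(Y)\subset\Z\oplus0$. Since $X(k_v)\neq\varnothing$, the inclusions above force $\Lambda_v(X)=\{0\}$ and $\Sigma_v(X)=\Z\oplus0$.

If $v\in S$ and $\rho_v(z)<\varepsilon$, then \eqref{near} gives a point $x\in X(L)$ with $\lambda(x)=\lambda(y)$.

If $v\in S$ and $\rho_v(z)\geq\varepsilon$, then \eqref{far} and \eqref{root} show that $C$ and all the $\cB_i(z)$ split over $L$. So $\mu_v$ divides $[L:k_v]$, and $\lambda(y)=0$. In particular $L\ne k_v$, and such a point contributes nothing to $\Lambda_v(Y)$. Its contribution to $\Sigma_v(Y)$ is a multiple of $(\mu_v,0)$, which lies in $\Sigma_v(X)$ by \eqref{mu}.

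This proves (2).
\end{proof}

\section{Brauer classes not induced by homogeneous spaces}\label{sec5}

Every Brauer class of a function field comes from a finite quotient of its absolute Galois group. In view of \cite{BT}, one might therefore hope to take for $Y$ a compactified homogeneous space of $\SL_N$ with finite stabilisers. Bad reduction prevents this.

\begin{prop}
Let $J/k$ be an elliptic curve with all its $2$-torsion rational, and with split multiplicative reduction at a finite place $v\nmid2$. Put $X=J\times J$. There is a class $\alpha\in\Br(X)[2]$ which is not of the form $f^*\beta$, where $f$ is a rational map from $X$ to a smooth compactification $Y$ of a homogeneous space of $\SL_N$ with finite geometric stabilisers, and $\beta\in\Br(Y)$.
\end{prop}

\begin{proof}
Let $\mathbb C_v$ be the completion of an algebraic closure of $k_v$, and write $J=\G_m/q^\Z$ over $\mathbb C_v$. Squaring defines an \'etale double cover $\G_m/(q^{1/2})^\Z\to J$. This isogeny descends to $k$, because $J[2]$ is rational. Let $\theta\in\HH^1(J,\mu_2)$ be its class, and let $\alpha$ be the cup product of the two pull-backs of $\theta$ to $X$.

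Let $L$ be the completion of $\mathbb C_v(u_1,u_2)$ for a real-valued monomial valuation in which the values of $q$, $u_1$, $u_2$ are linearly independent over $\Q$. Its residue field is algebraically closed of odd characteristic, and its value group is isomorphic to $\Q\oplus\Z^2$. The Sylow $2$-subgroups of its absolute Galois group are therefore abelian. The value of $\alpha$ at the point $(u_1,u_2)\in X(L)$ is the quaternion algebra $(u_1,u_2)$. It is not split, because the values of $1,u_1,u_2$ are distinct modulo twice the value group.

Suppose that $\alpha=f^*\beta$. Over the complete field $L$, evaluation of Brauer classes is locally constant, and dense open subsets of smooth varieties have dense sets of points. So $\beta(y)$ has order $2$ for some $L$-point $y$ of the homogeneous space.

Over $\mathbb C_v$ this space is $\SL_N/H$ for a finite group $H$. The point $y$ defines an $H$-torsor over $L$. Over an extension $L'/L$ of odd degree, this torsor reduces to an abelian subgroup $H'\subset H$. So $y$ lifts to $(\SL_N/H')(L')$. By Fischer's theorem $\SL_N/H'$ is stably rational over $\mathbb C_v$, so the unramified class $\beta$ pulls back to zero on it. Hence $L'$ splits $\beta(y)$, which is impossible for a class of order $2$.
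\end{proof}

\end{document}
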